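\documentclass[]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sB}{\mathcal{B}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{stat}{Statement}[section]
\newtheorem{proposition}[stat]{Proposition}
\newtheorem{theorem}[stat]{Theorem}
\newtheorem{lemma}[stat]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Displacement bounds for a random walk among moving traps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a random walk on $\Z^d$ conditioned, under the annealed law, to survive up to time $t$ in a Poisson field of moving traps. For $d=1$ we show that its maximal displacement is of order $(t\log t)^{1/3}$. This confirms the exponent $1/3$ conjectured by Athreya, Drewitz and Sun and identifies a logarithmic correction. For every finite killing rate, we also show that the walk is diffusive if and only if $d\geq5$. Its displacement is at most polylogarithmic for $d=2$ and at most $t^{1/4+o(1)}$ for $d=3$. The proofs apply the localisation argument of \cite{FLO} to an expansion in the signs of the excursions of the walk.
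\end{abstract}

\section{Introduction and main results.}

Consider the parabolic Anderson equation
\begin{equation*}
\frac{\partial u_t(x)}{\partial t}=\kappa\Delta u_t(x)-\gamma\,\xi_t(x)u_t(x),\qquad x\in\Z^d,\ t>0,
\end{equation*}
started from a unit mass at the origin. Here $\Delta$ is the discrete Laplacian and $\xi_t(x)$ is the number of {\it traps} at $x$ at time $t$. The traps are independent random walks with generator $\rho\Delta$, started from a Poisson field of density $\nu$. All four parameters are positive. The total mass of $\E u_t$ is the survival probability $Z_t$ of a random walk $X$ which has generator $\kappa\Delta$ and is killed at rate $\gamma\xi_s(X_s)$. It is known that $-\log Z_t$ is of order $\sqrt t$ for $d=1$, of order $t/\log t$ for $d=2$, and of order $t$ for $d\geq3$; see \cite{DGRS}. The equation with the opposite sign of $\gamma$ is studied in \cite{GdH}.

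Much less is known about the path of a walk that survives. For $d=1$, Athreya, Drewitz and Sun \cite{ADS1} showed that its maximal displacement lies between $ct^{1/3}$ and $t^{11/24+\epsilon}$, and they conjectured that $1/3$ is the right exponent. \"Oz \cite{Oz} obtained the upper exponent $5/11$ for the Brownian version of the model. The behaviour in higher dimensions is posed as an open problem in \cite{ADS2}. An invariance principle for $d\geq6$, with a positive diffusion constant when $\gamma$ is small, was later proved in \cite{ADS3}. As far as we know, the question of diffusivity has remained open for $2\leq d\leq5$. Our aim is to find the exact order of the displacement for $d=1$, and to decide in every dimension whether the walk is diffusive.

We need some notation. Let $\P$ be the law of $X$, with $X_0=0$. Let $\M$ be the intensity measure of the trap trajectories $Y:\R\to\Z^d$. Under $\M$, the path $Y$ is a stationary reversible random walk whose marginals are $\nu$ times counting measure. For a set of times $I$, put
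\begin{equation*}
L_I(X,Y):=\int_{I\cap[0,t]}\one\{X_s=Y_s\}\,\d s,\qquad V_I(X,Y):=e^{-\gamma L_I(X,Y)},
\end{equation*}
and $V:=V_{[0,t]}$. We allow {\it hard} traps, $\gamma=\infty$, for which $V_I=\one\{L_I=0\}$. The annealed law of the surviving walk is
\begin{equation}\label{law}
\P_t(\d X):=\frac1{Z_t}e^{-\Phi(X)}\,\P(\d X),\qquad \Phi(X):=\M[1-V(X,Y)].
\end{equation}
We write $\E_t$ for its expectation, $|x|$ for the maximum norm, and $\|X\|_t:=\sup_{s\leq t}|X_s|$.

\begin{theorem}\label{one}
Let $d=1$ and $\gamma\in(0,\infty]$. There are positive constants $c$ and $C$ such that
\begin{equation*}
\lim_{t\to\infty}\P_t\left(c\,(t\log t)^{1/3}\leq\|X\|_t\leq C\,(t\log t)^{1/3}\right)=1.
\end{equation*}
\end{theorem}

So the conjectured exponent is correct, although $\|X\|_t/t^{1/3}$ is not tight. In the next two dimensions the walk is confined more strongly.

\begin{theorem}\label{twothree}
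Let $\gamma\in(0,\infty]$. There is a constant $C$ such that, with $\P_t$-probability tending to one,
\begin{equation*}
\|X\|_t\leq C(\log t)^{7/2}\quad\text{if }d=2,\qquad \|X\|_t\leq Ct^{1/4}(\log t)^{1/2}\quad\text{if }d=3.
\end{equation*}
\end{theorem}

In particular, transience of the traps does not make the walk diffusive. The change occurs between dimensions four and five.

\begin{theorem}\label{high}
Let $\gamma\in(0,\infty)$. If $d=4$, then $\|X\|_t/\sqrt t\to0$ in $\P_t$-probability. If $d\geq5$, then there is $D\in(0,\infty)$ such that, under $\P_t$, the process $(X_{st}/\sqrt{Dt})_{0\leq s\leq1}$ converges in law to a standard Brownian motion.
\end{theorem}

Let us explain the method. Foondun, Liu and Omaba \cite{FLO} bound the second moment of a stochastic heat equation from below by expanding it into nonnegative chains of heat kernels. They keep only the chains lying in a parabolic region, where each kernel can be replaced by its value on the diagonal. We localise the trap trajectories in \eqref{law} in the same way. However, a numerical bound on $\Phi$ says little about $\P_t$ unless $Z_t$ is known very precisely. We therefore localise coefficient by coefficient. Once the distance of the walk from a hyperplane is given, $-\Phi$ is a polynomial in the signs of the excursions, and its nonconstant coefficients are nonnegative. Every localised piece of this polynomial yields an estimate under $\P_t$ in which $Z_t$ does not appear. This is Proposition \ref{key}.

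Several other ingredients have earlier sources. Embedding an Ising model by reflection is the idea behind Wolff's algorithm \cite{Wolff}; see \cite{CAP} for its use on random surfaces. The positivity argument is that of Griffiths' first inequality \cite{Griffiths,KS}. Reflections were applied to moving traps in \cite{PS}. For $d\geq5$ we use the renewal representation developed for the polaron in \cite{MV,BP}. Subdiffusivity for some self-attracting Brownian paths has been obtained by different methods in \cite{BSS}.

Section 2 contains the expansion and some a priori estimates. Theorems \ref{one} and \ref{twothree} are proved in Section 3, and Theorem \ref{high} in Section 4. Section 5 gives an extension. Constants $c,C$ may depend on $d,\kappa,\rho,\nu,\gamma$ and on parameters fixed in the argument, but never on $t$ or on the path. They may change from line to line.

\section{Preliminaries}

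We first list some standard estimates for the transition kernel $p_s$ of a trap; see \cite{LL}. We have $p_s(x)\leq p_s(0)\leq C(1+s)^{-d/2}$. For fixed $K$,
\begin{equation}\label{heat}
p_s(x)\geq cs^{-d/2}\qquad\text{if }s\geq\tfrac12\text{ and }|x|\leq K\sqrt s.
\end{equation}
The coordinates $Y^1,\dots,Y^d$ move independently. Their kernel $q_s(n)$ decreases in $|n|$ and satisfies $q_s(n-1)-q_s(n+1)=nq_s(n)/(\rho s)$. By the reflection principle, a trap started at $x$ therefore satisfies
\begin{equation}\label{half}
\Pr\left(Y_s=y,\ Y^1>0\text{ on }[0,s]\right)\geq c\,x_1y_1\,s^{-d/2-1}
\end{equation}
whenever $s\geq1$, $0<x_1,y_1\leq K\sqrt s$ and $|x-y|\leq K\sqrt s$.

Put $G(\ell):=1+\int_0^{\ell^2}p_s(0)\,\d s$, which is of order $\ell$, $\log\ell$ and $1$ for $d=1,2,3$. For $\ell$ large and $\ell\leq t$, a trap started outside $(-\ell,\ell)^d$ avoids $[-\ell/2,\ell/2]^d$ for a time $t$ with probability at least $c\pi(\ell)$, where
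\begin{equation}\label{escape}
\pi(\ell):=\begin{cases}1\wedge(\ell/\sqrt t)&\text{if }d=1,\\ 1/\log t&\text{if }d=2,\\ 1&\text{if }d=3.\end{cases}
\end{equation}
We will also use the inequality
\begin{equation}\label{soft}
1-e^{-\gamma L}\geq(\gamma\wedge1)\frac L{1+L}.
\end{equation}
Let $I$ be an interval of length at most $\ell^2$, and let $\Q$ be either $\M$ or the law of a trap started before $I$. The Markov property gives $\Q[L_I^2]\leq2G(\ell)\Q[L_I]$. By \eqref{soft} and the Cauchy--Schwarz inequality, for every path $X$,
\begin{equation}\label{hit}
\Q[1-V_I]\geq\frac{\gamma\wedge1}{3G(\ell)}\,\Q[L_I].
\end{equation}

We now set up the expansion. Fix $z\in\Z$, and put $\z:=(z,0,\dots,0)$ and $H:=\{x:x_1=z\}$. Let $\bar x$ be the mirror image of $x$ in $H$. Let $\hat x$ be whichever of $x,\bar x$ has first coordinate at least $z$. An {\it excursion} of a path is a maximal time interval that it spends off $H$. On $[0,t]$, the walk is determined by the folded path $\hat X$ and the signs $\sigma=(\sigma_1,\dots,\sigma_n)$ of its excursions. The same holds for a trap, but we give its excursions the opposite sign:
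\begin{equation*}
\sigma(s):=\sgn(X^1_s-z),\qquad \varepsilon(s):=-\sgn(Y^1_s-z).
\end{equation*}
Under $\M$, given $\hat Y$, the signs of the trap are independent and uniform. We write $\Av$ for the average over them. Under $\P$, given $\hat X$, the same is true of $\sigma$, except that $\sigma_1$ is prescribed when $z\neq0$. Now $\Phi$ is {\it even}, that is, invariant under $\sigma\mapsto-\sigma$. Hence for every even $F$,
\begin{equation*}
\E_t[F\mid\hat X]=\langle F\rangle:=\frac{\sum_\sigma Fe^{-\Phi}}{\sum_\sigma e^{-\Phi}},
\end{equation*}
where the sums run over all of $\{-1,1\}^n$.

A function of finitely many signs is a multilinear polynomial in a unique way. We write $F\succeq F'$ if all coefficients of $F-F'$ are nonnegative. The class of functions $F\succeq0$ is closed under sums, products, limits, and averaging over some of the signs.

\begin{lemma}\label{positive}
Fix $\hat X$ and $\hat Y$. As a function of the signs of both paths, $V_I\succeq0$ for every $I$. Consequently, the nonconstant coefficients of $-\Phi$ are nonnegative.
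\end{lemma}

\begin{proof}
Put $\theta(s):=\one\{\hat X_s=\hat Y_s\notin H\}$. Then
\begin{equation*}
\one\{X_s=Y_s\}=\one\{\hat X_s=\hat Y_s\}-\tfrac12\theta(s)\big(1+\sigma(s)\varepsilon(s)\big).
\end{equation*}
For $\gamma<\infty$ and $I\subset[0,t]$ this gives
\begin{equation}\label{expansion}
V_I(X,Y)=V_I(\hat X,\hat Y)\sum_{k=0}^\infty\frac1{k!}\left(\frac\gamma2\int_I\theta(s)\big(1+\sigma(s)\varepsilon(s)\big)\,\d s\right)^k\succeq0.
\end{equation}
The case $\gamma=\infty$ follows by taking a limit. Finally, $-\Phi=\M[\Av V-1]$. The only traps that contribute are those for which $\hat Y$ meets $\hat X$, and they have finite measure.
\end{proof}

With $\hat X$ fixed, call an even function $U$ of $\sigma$ a {\it part} if the nonconstant coefficients of $-\Phi-U$ are nonnegative. If $U$ is a part, $U'$ is even and $U\succeq U'$, then $U'$ is a part. We write $U(+)$ for the value of $U$ when all signs are $+1$.

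\begin{proposition}\label{key}
We have $\langle F\rangle\geq0$ for every $F\succeq0$. Moreover, let $U$ be a part.
\begin{enumerate}
\item[(a)] If $U\succeq0$, then $\langle e^{-U}\rangle\leq1$.
\item[(b)] If $U$ depends on at most $k$ signs, then $\langle e^{U(+)-U}\rangle\leq2^k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\langle\cdot\rangle'$ be the average with weight $e^{-\Phi-U}$. This weight is $\succeq0$, so every monomial has nonnegative average. Thus if $F\succeq0$, then $\langle F\rangle'$ is at least the constant coefficient of $F$. Taking $U=0$ proves the first claim. Next, $\langle e^{-U}\rangle=1/\langle e^U\rangle'$. In case (a), $e^U\succeq1$, so $\langle e^U\rangle'\geq1$. In case (b), with the product taken over the relevant signs,
\begin{equation*}
\langle e^U\rangle'\geq e^{U(+)}\Big\langle\prod_i\frac{1+\sigma_i}2\Big\rangle'\geq2^{-k}e^{U(+)}.\qedhere
\end{equation*}
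\end{proof}

As a first application, we show that the walk is at most diffusive in every dimension.

\begin{proposition}\label{increments}
Let $t\geq1$ and $0\leq s<r\leq t$. Put $h:=r-s$, and let $N$ be the number of jumps of $X$ in $(s,r]$. For all $x\geq0$,
\begin{equation*}
\P_t\big(N\geq C(1+h)+x\big)\leq Ce^{-cx},\qquad \P_t\big(|X_r-X_s|\geq x\big)\leq Ce^{-cx^2/(1+h+x)}.
\end{equation*}
\end{proposition}

\begin{proof}
Condition on the times and axes of all the jumps. These are determined by $\hat X$, whatever the value of $z$. Let $S_k$ be the sum of the first $k$ jumps of $X^1$ after time $s$, let $\eta$ be the next jump, and let $\lambda>0$. The event that $X^1=z$ just before the jump $\eta$ is determined by $\hat X$. On this event, $\eta$ is the sign of an excursion and
\begin{equation*}
-\eta\sinh(\lambda S_k)=\eta\,\sigma(s)\sinh\big(\lambda|X^1_s-z|\big)\succeq0.
\end{equation*}
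Summing over $z$, we see that $\eta\sinh(\lambda S_k)$ has nonpositive conditional mean. The addition formula for $\cosh$ now shows by induction that $\cosh(\lambda S_k)$ has conditional mean at most $(\cosh\lambda)^k$. The same holds for each coordinate, so
\begin{equation}\label{azuma}
\P_t\big(|X_r-X_s|\geq x\mid N\big)\leq2d\,e^{-x^2/(2N)}.
\end{equation}

It remains to bound $N$. By enlarging the interval we may assume that $h\geq1$. Given the path outside $I=(s,r)$, the path inside is a random walk bridge, reweighted by $\exp(-\M[V_{I^c}(1-V_I)])$. Counting the sites visited by $X-Y$ gives
\begin{equation*}
0\leq\M[V_{I^c}(1-V_I)]\leq\nu(1+N+2d\rho h).
\end{equation*}
Let $m$ be the $\ell^1$-norm of $X_r-X_s$. We bound the normalising constant from below by keeping only bridges with exactly $m$ jumps. The conditional probability of $\{N=n\}$ is then at most
\begin{equation*}
\frac{(2d\kappa h)^n/n!}{(\kappa h)^m/m!}\,e^{\nu(1+m+2d\rho h)}\leq C^{n+h}\frac{(\kappa h)^{n-m}}{(n-m)!}.
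\end{equation*}
This is at most $e^{-n}$ if $m\leq n/2$ and $n\geq C'h$. By \eqref{azuma}, $\P_t(N=n,\ m>n/2)\leq2de^{-n/(8d^2)}$. This proves the first bound, and the second follows from it and \eqref{azuma}.
\end{proof}

We record two consequences. First, a union bound over integer times shows that, for a suitable $C$, the event
\begin{equation*}
\sE:=\left\{|X_r-X_s|\leq C\sqrt{(r-s)\log t}+C\log t\ \text{ for all }0\leq s<r\leq t\right\}
\end{equation*}
has $\P_t$-probability tending to one. Second, Kolmogorov's chaining argument applies. For any intervals $[w,w+\tau]\subset[0,t]$ with $\tau\to\infty$, the processes
\begin{equation}\label{rescaled}
\big(\tau^{-1/2}(X_{w+s\tau}-X_w)\big)_{0\leq s\leq1}
\end{equation}
are tight under $\P_t$, their limit points are continuous, and every moment of their supremum is bounded.

The last two lemmas concern $d=1$ only.

\begin{lemma}\label{survival}
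Let $d=1$ and $A\geq1$. Suppose that $|X|\leq A$ on an interval $I\subset[0,t]$ of length $T$. For a trap which is at $y$ at one endpoint of $I$, the mean of $V_I$ is at most $C(A+|y|)/\sqrt T$.
\end{lemma}

\begin{proof}
By reversibility we may take the left endpoint. Replace $X$ by $0$ at all times after $I$. Let $\zeta$ be the time that the trap takes to kill $X$, so that the mean of $V_I$ is $\Pr(\zeta\geq T)$. The time $\tau_0$ needed to reach $0$ from $y$ satisfies $\E[\tau_0\wedge T]\leq C|y|\sqrt T$. After this time, split the trajectory into cycles, each consisting of a run of length $A^2$ followed by a wait until the trap is at $0$. The length of a cycle, truncated at $T$, has mean at most $CA\sqrt T$. By \eqref{heat} and \eqref{hit}, each cycle kills with conditional probability at least $c$. So the expected number of cycles begun before $\zeta$ is bounded, and $\E[\zeta\wedge T]\leq C(A+|y|)\sqrt T$. Markov's inequality finishes the proof.
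\end{proof}

The next bound is of the kind used in \cite{ADS1}. Its first step is a form of the Pascal principle; see \cite{DGRS}.

\begin{lemma}\label{density}
If $d=1$ and $t\geq1$, then $\d\P_t/\d\P\leq\exp(Ct^{1/3})$.
\end{lemma}

\begin{proof}
Let $\Phi_*$ be the $\M$-measure of the traps that visit $0$ during $[0,t]$. By Lemma \ref{positive}, folding a path does not increase $\Phi$. After repeated folding and a translation, we obtain $\Phi(X)\geq\Phi(X')$ for a path $X'$ with values in $\{0,1\}$. Under $\M$, the first visit to $0$ in $[0,t]$ has an atom $\nu$ at time $0$, and by reversibility it has density at most $Cs^{-1/2}$ afterwards. Lemma \ref{survival} gives
\begin{equation*}
\Phi(X')\geq\Phi_*-\nu-C\int_0^ts^{-1/2}(t-s)^{-1/2}\,\d s\geq\Phi_*-C.
\end{equation*}
On the other hand, a trap that meets $X$ visits $[-\|X\|_t,\|X\|_t]$, so $\Phi(X)\leq\Phi_*+2\nu\|X\|_t$. Since $\P(\|X\|_t\leq t^{1/3})\geq\exp(-Ct^{1/3})$, we get $Z_t\geq\exp(-\Phi_*-Ct^{1/3})$.
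\end{proof}

\section{Proofs of Theorems \ref{one} and \ref{twothree}.}

In this section $d\leq3$. Let $R_t$ equal $(t\log t)^{1/3}$, $(\log t)^{7/2}$ and $t^{1/4}(\log t)^{1/2}$ for $d=1,2,3$ respectively. Fix $K_0\geq1$. Throughout, $A$ is a power of two with $R_t\leq A\leq K_0\sqrt t$, and $t$ is large, depending on $K_0$. We will show that a path with $\|X\|_t\leq A$ is very likely to satisfy $\|X\|_t\leq A/2$, unless $A$ is of order $R_t$.

For $|z|\leq A$, put $B_z:=\z+[-2A,2A]^d$, and let $\sB_z$ be the event that $X$ stays in $B_z$ up to time $t$. This event is determined by $\hat X$ and contains $\{\|X\|_t\leq A\}$. We first rule out large oscillations over times of order $A^2$.

\begin{proposition}\label{local}
For every $K\geq1$ there is $C_1$, not depending on $K_0$, such that for all large $t$ and all $A\geq C_1R_t$,
\begin{equation*}
\P_t\Big(\sE,\ \|X\|_t\leq A,\ \sup_{|r-s|\leq KA^2}|X^1_r-X^1_s|>A/8\Big)\leq\frac1t,
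\end{equation*}
where $r$ and $s$ range over $[0,t]$.
\end{proposition}

\begin{proof}
Put $a:=A/64$ and $b:=A^2\wedge(t/8)$. Given $s,r$ as in the event, choose a third time in $[0,t]$ which is within $5b$ of $s$ and at distance at least $b$ from both $s$ and $r$. The triangle inequality then yields times $s_1,s_2$ and integers $|z|\leq A$, $0\leq w\leq t$ such that
\begin{equation}\label{crossing}
\begin{gathered}
s_1,s_2\in W_0:=[w,w+(K+6)A^2],\qquad s_2-s_1\geq b,\\
X^1_{s_1}-z\text{ and }X^1_{s_2}-z\text{ have opposite signs and modulus at least }2a.
\end{gathered}
\end{equation}
There are at most $t^2$ pairs $(z,w)$. We fix one of them and work on $\sB_z$.

Let $W$ be the $A^2$-neighbourhood of $W_0$ in $\R$. Let $\sT$ be the set of traps which satisfy $|Y^1-z|>a/2$ on $W$ and avoid $B_z$ on $[0,t]\setminus W$. This set is determined by $\hat Y$, so $U:=\M[V-1;\sT]$ is a part. It depends only on the signs of the excursions for which $|X^1-z|>a/2$ at some time in $W$. Their number $k$ is determined by $\hat X$. On $\sE$, a displacement of $a/2$ takes a time at least $ca^2/\log t$, so $k\leq C\log t$.

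Pair each $Y\in\sT$ having $Y^1>z$ on $W$ with its mirror image. For such $Y$ we have $V(\hat X,Y)=V_W(X,Y)V_W(X,\bar Y)$ and $V(\hat X,\bar Y)=1$. So the pair contributes
\begin{equation*}
F(Y):=\big(1-V_W(X,Y)\big)\big(1-V_W(X,\bar Y)\big)
\end{equation*}
to $U(+)-U$. Let $\sT_0$ be the set of traps with $Y^1>z+a/2$ on $W$ and $Y^1\geq z+4A$ at both ends of $W$. The Markov property and \eqref{escape} give
\begin{equation}\label{gain}
U(+)-U\geq c\,\pi(A)^2\,\M[F;\sT_0].
\end{equation}
We now bound the right side from below when $\sE$ and \eqref{crossing} hold.

\medskip
{\it The case $d=2,3$.} There are intervals $I_1,I_2\subset[s_1,s_2]$ of length $h=ca^2/\log t$, with $s_i\in I_i$, on which $|X^1-z|\geq a$. Put $L_i:=L_{I_i}(\hat X,Y)$. By \eqref{soft},
\begin{equation*}
\M[F;\sT_0]\geq c\int_{I_1}\int_{I_2}p_{r_2-r_1}(\hat X_{r_2}-\hat X_{r_1})\,\Q_{r_1,r_2}\left[\frac{\one_{\sT_0}}{(1+L_1)(1+L_2)}\right]\d r_2\,\d r_1,
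\end{equation*}
where $\Q_{r_1,r_2}$ is $\M$ conditioned on $Y_{r_i}=\hat X_{r_i}$ for $i=1,2$. Here $r_2-r_1$ is of order $A^2$. By \eqref{heat} the kernel is at least $cA^{-d}$. By \eqref{half} and the invariance principle, $\Q_{r_1,r_2}(\sT_0)\geq c$. For $s\in I_i$ we have $\Q_{r_1,r_2}(Y_s=x)\leq C(1+|s-r_i|)^{-d/2}$, so $L_i$ has mean at most $CG(A)$. By Markov's inequality, the expectation in the integral is at least $cG(A)^{-2}$. Therefore
\begin{equation*}
U(+)-U\geq c\,\frac{\pi(A)^2A^{4-d}}{G(A)^2(\log t)^2}\geq(\log t)^2
\end{equation*}
for large $t$. The constant $c$ here depends on $K_0$, but the final bound does not.

\medskip
{\it The case $d=1$.} Write $Y_s=z+y+\omega_s$ with $\omega_w=0$, and keep only the integers $y\in[a,3a/2]$. Call $y$ {\it thin} if, from time $w$ on, the first sojourn of $X-\omega$ at $z+y$ or the first sojourn of $X+\omega$ at $z-y$ lasts less than $\delta$. When $X$ has law $\P$, each of $X\pm\omega$ is a simple random walk, whose first sojourns at distinct sites are independent exponential variables. So for a small fixed $\delta$, the probability that more than half of the values $y$ are thin is at most $e^{-a}$. We have $a/t^{1/3}\to\infty$. By Lemma \ref{density} and Markov's inequality, outside a set of paths of $\P_t$-probability $e^{-a/4}$, this event has probability at most $e^{-a/4}$ given $X$.

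With probability at least $c$, we have $|\omega|\leq a/4$ on $W_0$. In that case \eqref{crossing} shows that both processes $X\pm\omega-z$ cross all of $[-3a/2,3a/2]$ during $[s_1,s_2]$. The sojourns above are then over by time $s_2$, and $F\geq(1-e^{-\gamma\delta})^2$ whenever $y$ is not thin. Such a trajectory on $W_0$ extends to an element of $\sT_0$ with probability at least $c$. Summing over $y$ gives $\M[F;\sT_0]\geq cA$. By \eqref{gain},
\begin{equation*}
U(+)-U\geq c\min(A,A^3/t)\geq c\,C_1^3\log t,
\end{equation*}
and $c$ depends on neither $K_0$ nor $C_1$.

\medskip
Proposition \ref{key}(b) gives
\begin{equation*}
\P_t\big(\sB_z,\ k\leq C\log t,\ U(+)-U\geq x\big)\leq t^Ce^{-x}.
\end{equation*}
We choose $C_1$ large and sum over $(z,w)$ to finish the proof.
\end{proof}

To control slow drifts, we attach a centre to each time window. Fix a smooth even function $\chi:\R\to[0,1]$ which vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. For an integer $\ell$, put
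\begin{equation*}
f_\ell(y):=\sgn(y_1)\one\{\ell<|y_1|\leq2\ell\}\prod_{i\geq2}\one\{|y_i|\leq\ell\},\qquad\psi_\ell(y):=\chi(y_d/\ell).
\end{equation*}
For windows $J^+=[v,v+\ell^2]$ and $J^-=[v-\ell^2,v]$ contained in $[0,t]$, define
\begin{equation*}
M^\pm_{v,\ell}(z):=\M\big[f_\ell(Y_v-\z)\,\psi_\ell(Y_{v\pm\ell^2}-\z)\,(1-V_{J^\pm})\big].
\end{equation*}
If we fold at level $z$ and average over the signs of the trap, we find that
\begin{equation}\label{Mpositive}
M^\pm_{v,\ell}(z)=\M\big[|f_\ell|(Y_v-\z)\,\psi_\ell(Y_{v\pm\ell^2}-\z)\Av(\varepsilon(v)V_{J^\pm})\big]\succeq0.
\end{equation}
This polynomial is odd in $\sigma$ and involves only the excursions that meet $J^\pm$. It follows that $M^\pm_{v,\ell}(z)\geq0$ at $z=\min_{J^\pm}X^1$ and that $M^\pm_{v,\ell}(z)\leq0$ at $z=\max_{J^\pm}X^1$.

\begin{lemma}\label{slope}
There is an integer $K_1\geq8$ such that if $\|X\|_t\leq A$, $\ell\geq K_1A$ and $-A\leq z<A$, then
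\begin{equation*}
M^\pm_{v,\ell}(z)-M^\pm_{v,\ell}(z+1)\geq c\,\ell/G(\ell).
\end{equation*}
\end{lemma}

\begin{proof}
By reversibility it is enough to treat $J=J^+$. We assume that $\gamma<\infty$. The constants below are uniform in $\gamma\geq1$, so hard traps follow by a limit. We shift $z$ first in $f_\ell$ and then in $\psi_\ell$.

Write $1-V_J=\gamma\int_J\one\{Y_s=X_s\}V_{[s,v+\ell^2]}\,\d s$. The shift in $f_\ell$ contributes
\begin{equation*}
\int_Jg_{s-v}(X_s-\z)\,m(s)\,\d s,
\end{equation*}
where $m(s):=\gamma\M[\psi_\ell(Y_{v+\ell^2}-\z)V_{[s,v+\ell^2]};\,Y_s=X_s]\geq0$ and
\begin{equation*}
\begin{aligned}
g_r(x):=\big[q_r(\ell+1-x_1)&-q_r(2\ell+1-x_1)\\
&+q_r(\ell+x_1)-q_r(2\ell+x_1)\big]\prod_{i\geq2}\sum_{|n|\leq\ell}q_r(n-x_i).
\end{aligned}
\end{equation*}
For $|x|\leq\ell/4$, the monotonicity of $q_r$ gives $g_r(x)\geq0$ for all $r$. The local limit theorem gives $g_r(x)\geq c/\ell$ for $\ell^2/2\leq r\leq\ell^2$. Let $J'$ be the second half of $J$ and $J''$ its third quarter. From any starting point, the mean of $\psi_\ell$ after a time $\ell^2/4$ is at least $c$. Hence, by \eqref{hit},
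\begin{equation*}
\int_{J'}m(s)\,\d s=\M\big[\psi_\ell(Y_{v+\ell^2}-\z)(1-V_{J'})\big]\geq c\,\M[1-V_{J''}]\geq c\,\ell^2/G(\ell).
\end{equation*}
The first contribution is thus at least $c\ell/G(\ell)$.

The shift in $\psi_\ell$ contributes nothing if $d\geq2$. If $d=1$, write instead $1-V_J=\gamma\int_JV_{[v,s]}\one\{Y_s=X_s\}\,\d s$ and apply the Markov property at time $s$. The function $p_r*\psi_\ell$ is even, and its second differences are at most $C/\ell^2$ in modulus. So its first differences at $X_s-z$ are at most $CA/\ell^2$ in modulus. Summing over the $2\ell$ starting points bounds this contribution by $CA/\ell\leq C/K_1$. Since $\ell/G(\ell)\geq c$, the result follows for large $K_1$.
\end{proof}

Under the hypotheses of the lemma, the linear interpolation of $M^\pm_{v,\ell}$ has a unique zero in $[-A,A]$. We call it the {\it centre} $c^\pm(v,\ell)$. It lies between the minimum and the maximum of $X^1$ on $J^\pm$. The next proposition is the main localisation step.

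\begin{proposition}\label{centres}
Put $\delta(\ell):=C_2\sqrt{\log t}\;\ell^{d/2-1}G(\ell)/\pi(\ell)$, where $C_2$ is a large constant. Outside an event of $\P_t$-probability at most $1/t$, the bound $\|X\|_t\leq A$ implies that
\begin{equation*}
|c^-(v,\ell')-c^+(v',\ell)|\leq\delta(\ell)
\end{equation*}
for all integers $\ell\geq K_1A$, $\ell'\in\{\ell,2\ell\}$ and $v,v'$ such that $\ell^2\leq v'-v\leq20\ell^2$ and both windows lie in $[0,t]$.
\end{proposition}

\begin{proof}
Call the two windows $I$ and $J$, fix $|z|\leq A$, and work on $\sB_z$. Let $\sT$ now be the set of traps which avoid $B_z$ on $[0,t]\setminus(I\cup J)$ and avoid $H$ on $[v,v']$. For such a trap $V=V_IV_J$. Exactly one of its excursions meets both windows, and its sign is $\varepsilon(v)=\varepsilon(v')$. Therefore
\begin{equation*}
\Av V=(\Av V_I)(\Av V_J)+\alpha_I\alpha_J\succeq\alpha_I\alpha_J,
\end{equation*}
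where $\alpha_I:=\Av(\varepsilon(v)V_I)\succeq0$ and $\alpha_J:=\Av(\varepsilon(v')V_J)\succeq0$. So $\M[\alpha_I\alpha_J;\sT]$ is a part.

The factors $\alpha_I$ and $\alpha_J$ depend on the trap only through its folded path on $I$ and on $J$ respectively. We keep the traps with $f_{\ell'}(Y_v-\z)=f_\ell(Y_{v'}-\z)=1$ and $Y^1>z+2A$ on $[v,v']$, and we apply the Markov property at the four endpoints. By \eqref{half}, the kernel across $[v,v']$ is at least $c\ell^{-d}$. By \eqref{escape}, the probability of avoiding $B_z$ after $J$ is at least $c\pi(\ell)\psi_\ell(Y_{v'+\ell^2}-\z)$, and similarly before $I$. By symmetry, the traps with $f=1$ account for half of \eqref{Mpositive}. We obtain
\begin{equation*}
\M[\alpha_I\alpha_J;\sT]\succeq U:=c\,\pi(\ell)^2\ell^{-d}M^-_{v,\ell'}(z)M^+_{v',\ell}(z)\succeq0.
\end{equation*}
Proposition \ref{key}(a) now gives $\P_t(\sB_z,\ U\leq-6\log t)\leq t^{-6}$.

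Suppose that the centres differ by more than $\delta(\ell)$, which is at least $2$. Then some integer $z$ lies between them, at distance at least $\delta(\ell)/4$ from each. For this $z$, Lemma \ref{slope} gives
\begin{equation*}
U\leq-c\,\pi(\ell)^2\ell^{2-d}G(\ell)^{-2}\delta(\ell)^2=-c\,C_2^2\log t.
\end{equation*}
We take $C_2$ large and sum over the at most $t^4$ choices of $(z,v,v',\ell,\ell')$.
\end{proof}

\noindent{\it Proof of Theorem \ref{twothree} and of the upper bound in Theorem \ref{one}.}
Let $A\geq C_3R_t$, with $C_3$ large. Suppose that $\sE$ holds and that $\|X\|_t\leq A$. Discard the exceptional events of Proposition \ref{centres} and of Proposition \ref{local} with $K=5K_1^2$. We claim that $|X^1|\leq A/2$ on $[0,t]$.

Put $\ell_j:=2^jK_1A$. If $t<4\ell_0^2$, the claim follows from Proposition \ref{local}. Otherwise let $n$ be the largest integer with $4\ell_n^2\leq t$, and put $D_j:=[\ell_j^2,t-3\ell_j^2]\cap\Z$ for $j\leq n$. Given $j<n$ and $v\in D_j$, let $\tilde v$ be the nearest point of $D_{j+1}$, so that $|v-\tilde v|\leq12\ell_j^2$. Comparing both centres with $c^+(\max(v,\tilde v)+\ell_j^2,\ell_j)$, we get
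\begin{equation*}
|c^-(v,\ell_j)-c^-(\tilde v,\ell_{j+1})|\leq2\delta(\ell_j).
\end{equation*}
Since $t<16\ell_n^2$, the same comparison shows that any two centres $c^-(v,\ell_n)$ with $v\in D_n$ differ by at most $2\delta(\ell_n)$. So any two centres $c^-(v,\ell_0)$ with $v\in D_0$ differ by at most $4\sum_{j\leq n}\delta(\ell_j)$. By Proposition \ref{local}, every $X^1_s$ is within $A/8$ of one of these centres. Hence
\begin{equation*}
\sup_{s\leq t}|X^1_s|\leq\frac A4+4\sum_{j\leq n}\delta(\ell_j).
\end{equation*}
The sum is at most $C\sqrt{t\log t/A}$ if $d=1$, and at most $CR_t$ if $d=2,3$. The claim follows for a constant $C_3$ that does not depend on $K_0$.

We apply the claim to each coordinate and to each of the $O(\log t)$ values of $A$. This gives
\begin{equation*}
\limsup_{t\to\infty}\P_t(\|X\|_t>C_3R_t)\leq\limsup_{t\to\infty}\P_t(\|X\|_t>K_0\sqrt t/2).
\end{equation*}
By the tightness of \eqref{rescaled}, the right side tends to zero as $K_0\to\infty$.\qed

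\medskip
\noindent{\it Proof of the lower bound in Theorem \ref{one}.}
Now let $A:=\epsilon(t\log t)^{1/3}$. Choose at least $t^{1/4}$ disjoint intervals $W=(w,w+A^2)$ in $[t/3,2t/3]$. Let $E_W$ be the event that $|X|\leq A$ on $[0,t]\setminus W$ and $A<\sup_W|X|\leq3A$. These events are disjoint.

Condition on the path outside $W$, and suppose that it stays in $[-A,A]$ up to time $t$. Inside $W$ we have a bridge with the weight $\exp(-\M[V_{W^c}(1-V_W)])\leq1$. By the invariance principle for bridges, the unweighted bridge produces $E_W$ with probability at least $c$. On $E_W$, Lemma \ref{survival} gives
\begin{equation*}
\M[V_{W^c}(1-V_W)]\leq\frac Ct\,\M\Big[(A+|Y_w|)(A+|Y_{w+A^2}|);\ \min_W|Y|\leq3A\Big]\leq\frac{CA^3}t.
\end{equation*}
For the last step, note that if the trap oscillates by $O$ on $W$, then each of the two factors and the number of possible starting points are at most $C(A+O)$, while $\E O^3\leq CA^3$. We conclude that $\P_t(E_W)\geq ct^{-C\epsilon^3}\P_t(\|X\|_t\leq A)$. Summing over $W$ yields
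\begin{equation*}
\P_t(\|X\|_t\leq A)\leq Ct^{C\epsilon^3-1/4},
\end{equation*}
which tends to zero when $\epsilon$ is small.\qed

\section{Proof of Theorem \ref{high}.}

In this section $\gamma<\infty$. When $d=4$, the localised part at each scale is only of order one, so we have to accumulate its effect over many scales.

Put $\Sigma(s,r):=\E_t(X^1_r-X^1_s)^2$. Let $s<v<r$ and fold at level $z$. The event $\{X^1_v=z\}$ is determined by $\hat X$, and on this event $(X^1_s-X^1_v)(X^1_r-X^1_v)\succeq0$. Summing over $z$, we obtain
\begin{equation}\label{subadditive}
\Sigma(s,v)+\Sigma(v,r)-\Sigma(s,r)=2\,\E_t\big[(X^1_s-X^1_v)(X^1_r-X^1_v)\big]\geq0.
\end{equation}
The next proposition shows that near equality is very restrictive.

\begin{proposition}\label{four}
Let $d=4$. Fix $K\geq1$, a point $v\in(0,1)$, and closed intervals $I\subset[0,v)$ and $J\subset(v,1]$. Let $\eta$ denote the rescaled process \eqref{rescaled}, and put
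\begin{equation*}
Q:=\int_I(\eta^1_s-\eta^1_v)\,\d s\int_J(\eta^1_r-\eta^1_v)\,\d r,\qquad \mathcal G:=\Big\{\sup_{s\leq1}|\eta_s-\eta_v|<K\Big\}.
\end{equation*}
There is $\beta>0$, not depending on $t$, $w$ or $\tau$, such that for all large $\tau$,
\begin{equation*}
\E_t\big[e^{-\beta Q}-1+\beta Q;\ \mathcal G\big]\leq\beta\,\E_tQ.
\end{equation*}
\end{proposition}

\begin{proof}
Put $I':=w+\tau I$ and $J':=w+\tau J$. Fold at level $z$ and work on $\mathcal G\cap\{X^1_{w+\tau v}=z\}$, which is determined by $\hat X$. In \eqref{expansion}, keep only the terms of second order that have one time in $I'$ and the other in $J'$. The average $\Av(\varepsilon(s)\varepsilon(r))$ equals $1$ if $s$ and $r$ lie in the same excursion of the trap, and $0$ otherwise. Hence
\begin{equation*}
\frac{\gamma^2}4\int_{I'}\int_{J'}\sigma(s)\sigma(r)\,\M\big[V(\hat X,\hat Y);\sT_{s,r}\big]\,\d r\,\d s
\end{equation*}
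is a part, where $\sT_{s,r}:=\{Y_s=\hat X_s,\ Y_r=\hat X_r,\ Y^1>z\text{ on }[s,r]\}$. By \eqref{half},
\begin{equation*}
\M(\sT_{s,r})\geq c\,\tau^{-3}|X^1_s-z|\,|X^1_r-z|.
\end{equation*}
Given $\sT_{s,r}$, the last three coordinates of the trap form a bridge on $[s,r]$, with displacement $O(\sqrt\tau)$, and are free outside this interval. They take any given value at time $s'$ with probability at most $C(1+|s'-s|)^{-3/2}+C(1+|s'-r|)^{-3/2}$. So $L_{[0,t]}(\hat X,\hat Y)$ has bounded conditional mean. By Jensen's inequality, $V(\hat X,\hat Y)$ has conditional mean at least $c$.

After rescaling, this shows that $\beta Q$ is a part for some $\beta>0$. Since $Q\succeq0$, Proposition \ref{key}(a) and a sum over $z$ give $\E_t[e^{-\beta Q}-1;\mathcal G]\leq0$. The relation $Q\succeq0$ also holds on $\mathcal G^c\cap\{X^1_{w+\tau v}=z\}$, so $\E_t[Q;\mathcal G]\leq\E_tQ$.
\end{proof}

\noindent{\it Proof of Theorem \ref{high} for $d=4$.}
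By tightness and symmetry, it is enough to show that $\Sigma(0,T)=o(T)$ for $T=bt$, where $b\in(0,1]$ is fixed. Suppose instead that $\Sigma(0,T)\geq\epsilon T$ along a sequence $t\to\infty$.

Let $\Sigma_j$ be the sum of $\Sigma$ over the $2^j$ dyadic subintervals of $[0,T]$. Put $m:=\lfloor\frac12\sqrt{\log_2T}\rfloor$. By \eqref{subadditive} and Proposition \ref{increments},
\begin{equation*}
\epsilon T\leq\Sigma_0\leq\Sigma_1\leq\dots\leq\Sigma_{m^2}\leq CT.
\end{equation*}
So $\Sigma_{j+m}-\Sigma_j\leq CT/m$ for some $j\leq m^2-m$. For an interval $W$ of generation $j$, let $\Lambda(W)\geq0$ be the sum of $\Sigma$ over its $2^m$ subintervals of generation $j+m$, minus $\Sigma(W)$. For large $t$,
\begin{equation*}
\sum_W\big(\Sigma(W)-\sqrt m\,\Lambda(W)\big)\geq\epsilon T/2.
\end{equation*}
Hence there is an interval $W=[w,w+\tau]$, with $\tau\geq T^{3/4}$, such that $\Sigma(W)\geq\epsilon\tau/2$ and $\Lambda(W)\leq C\tau/\sqrt m$. By subadditivity, the left side of \eqref{subadditive} is at most $\Lambda(W)$ for any three points of the subdivision of $W$.

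Let $\eta$ be a limit point of \eqref{rescaled} along these intervals. It is continuous, and the moments converge. Thus $\E(\eta^1_1)^2\geq\epsilon/2$, and $\E[(\eta^1_s-\eta^1_v)(\eta^1_r-\eta^1_v)]=0$ for all $s<v<r$. In Proposition \ref{four} we therefore have $\E_tQ\to0$. The function $e^{-x}-1+x$ is positive for $x\neq0$, the set $\mathcal G$ is open, and $K$ is arbitrary. So $Q=0$ almost surely for the limit process.

This holds simultaneously for all rational $v$ and all $I,J$ with rational endpoints. Shrinking $I$ to $\{0\}$ and $J$ to $\{1\}$, we find that $\eta^1_v\in\{\eta^1_0,\eta^1_1\}$ for all $v$. By continuity, $\eta^1_1=\eta^1_0=0$. This is a contradiction.\qed

\medskip
\noindent{\it Proof of Theorem \ref{high} for $d\geq5$.}
The identity $e^{-x}=1-x+\iint_{0<a<b<x}e^{-(b-a)}\,\d a\,\d b$ gives
\begin{equation*}
\nu\gamma t-\Phi(X)=\iint_{0<s<r<t}\Gamma^X(s,r)\,\d s\,\d r,
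\end{equation*}
where $\Gamma^X(s,r):=\gamma^2\M[V_{[s,r]};\,Y_s=X_s,\,Y_r=X_r]$. This kernel depends only on the increments of $X$ in $[s,r]$, and $0\leq\Gamma^X(s,r)\leq\nu\gamma^2p_{r-s}(0)$. Since $d\geq5$,
\begin{equation*}
B:=\nu\gamma^2\int_0^\infty s\,p_s(0)\,\d s<\infty.
\end{equation*}
With $\tilde Z_t:=e^{\nu\gamma t}Z_t$, we get $\tilde Z_s\tilde Z_r\leq\tilde Z_{s+r}\leq e^B\tilde Z_s\tilde Z_r$. By Fekete's lemma there is $\lambda\geq0$ such that
\begin{equation}\label{renewalbound}
e^{-B}\leq\zeta(t):=e^{-\lambda t}\tilde Z_t\leq1\qquad\text{for all }t\geq0.
\end{equation}

As in \cite{MV,BP}, we expand the exponential. This gives a measure
\begin{equation*}
\mathbf W_t:=e^{-\lambda t}\,\P(\d X)\sum_{n\geq0}\frac1{n!}\prod_{i=1}^n\Gamma^X(s_i,r_i)\,\d s_i\,\d r_i
\end{equation*}
on paths together with finite families of intervals $(s_i,r_i)\subset(0,t)$. Its mass is $\zeta(t)$, and its normalised path marginal is $\P_t$. Call an integer $j\in(0,t)$ a {\it cut} if it lies in none of the intervals. On the event that $j$ is a cut, $\mathbf W_t$ factorises as $\mathbf W_j\otimes\mathbf W_{t-j}$. Let $\mu(s)$ be the $\mathbf W_s$-mass of the configurations without cuts. Decomposing at the last cut, we have for integers $n\geq0$ and $\theta\in(0,1]$,
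\begin{equation}\label{renewal}
\zeta(n+\theta)=\sum_{i=0}^n\zeta(n-i)\,\mu(i+\theta).
\end{equation}
For $\theta=1$ this is a renewal equation. Together with \eqref{renewalbound}, it gives
\begin{equation*}
1-x\leq1-\sum_{j\geq1}\mu(j)x^j\leq e^B(1-x),\qquad0<x<1.
\end{equation*}
So $(\mu(j))_{j\geq1}$ is a probability distribution with finite mean $\bar\mu$. Since $\mu(1)>0$, the renewal theorem gives $\zeta(n)\to1/\bar\mu$. Extending a path without adding intervals shows that $\mu(i+\theta)\leq e^\lambda\mu(i+1)$. Hence \eqref{renewal} converges as $n\to\infty$, uniformly in $\theta$. It follows that
\begin{equation}\label{ratio}
\zeta(t-j)/\zeta(t)\to1\qquad\text{as }t-j\to\infty,\text{ uniformly in integers }j\geq0.
\end{equation}

The configurations of integer length without cuts thus form a probability law; call a sample from it a {\it piece}. Its displacement is invariant in law under the symmetries of the lattice, also given its length. Let $m(j)$ be the second moment of the first coordinate of the displacement, given that the length is $j$. Under $\mathbf W_n/\zeta(n)$, the pieces are independent and centred given the cuts. Each interval $[i,i+j]\subset[0,n]$ with integer endpoints is a piece with probability $\zeta(i)\mu(j)\zeta(n-i-j)/\zeta(n)\geq e^{-2B}\mu(j)$. By Proposition \ref{increments},
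\begin{equation*}
e^{-2B}\sum_{j\leq n}(n-j+1)\mu(j)m(j)\leq\E_n(X^1_n)^2\leq Cn.
\end{equation*}
So $D:=\bar\mu^{-1}\sum_j\mu(j)m(j)$ is finite. It is positive because $\mu(1)m(1)>0$.

Finally, fix $b<1$ and stop the path at the first cut $j\geq bt$. On $\{j<t\}$, the stopped configuration has density $\zeta(t-j)/\zeta(t)$ with respect to a concatenation of independent pieces stopped in the same way. For independent pieces, $j-bt=o(t)$ in probability. By \eqref{ratio}, the total variation distance between the two laws tends to zero. Donsker's theorem and the law of large numbers for the pieces give the Brownian limit along the cuts, and the largest gap between these cuts is $o(t)$ in probability. Every limit point of $(X_{st}/\sqrt{Dt})_{s\leq1}$ is continuous, so it is a standard Brownian motion on $[0,b]$. We let $b\uparrow1$ and use the tightness of \eqref{rescaled} to conclude.\qed

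\section{An extension.}

A part remains a part when further traps are added. Our results therefore carry over to mixtures.

\begin{theorem}
Suppose that there are finitely many independent species of traps, with positive parameters $(\nu_i,\rho_i,\gamma_i)$. Then Theorems \ref{one} and \ref{twothree} hold, and so does Theorem \ref{high} if every $\gamma_i$ is finite.
\end{theorem}

\begin{proof}
Now $\Phi=\sum_i\Phi_i$, and Lemma \ref{positive} applies to each term. A part for $\Phi_1$ is then a part for $\Phi$, so we may carry out every localisation with the first species alone. In Proposition \ref{increments}, in Lemma \ref{density} and in the lower bound of Theorem \ref{one}, we add the bounds for the individual species. For $d\geq5$ we add their kernels $\Gamma^X$.
\end{proof}

Some questions remain. We have not proved matching lower bounds for $d=2,3,4$, and Theorem \ref{high} does not cover hard traps. A formal quadrat
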